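\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{pf}{Proof}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\P{{\mathcal P}}
\def\Q{{\mathcal Q}}
\def\T{{\mathcal T}}
\def\m{{\mathfrak m}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\HMF}{{\rm HMF}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\Dsg}{\D_{\rm sg}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}
\title{Singularity categories of surfaces and stability conditions}
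\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that an isolated complex hypersurface singularity of dimension two is not determined by its singularity category as a triangulated category.
There are families of such singularities, with arbitrarily many moduli, along which this category is constant.
The proof combines a semistable reduction theorem for ungraded matrix factorizations with a stability condition on the category of exact triangles of graded ones.
\end{abstract}
\maketitle

\section{Introduction}
A basic problem about any invariant is to decide how much it remembers.
The singularity category $\Dsg(R)$ of a ring $R$ is the quotient of its bounded derived category by the perfect complexes.
For a hypersurface it is the homotopy category of matrix factorizations (\cite{Eis,Buc}).
Hua--Keller recovered the Tjurina algebra of an isolated complex hypersurface singularity from the natural dg enhancement of $\Dsg(R)$, and deduced from the Mather--Yau theorem that this enhancement and the dimension determine $R$ (\cite{HK}).
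Kalck extended this to singularities of different dimensions (\cite{Kal}).

One would like to know whether the triangulated category alone is enough.
This is tied to the problem of uniqueness of enhancements for matrix factorizations (see \cite{CS}).
Uniqueness holds for categories of finite type, in particular for Du Val singularities, by Muro (\cite{Mur}).
It holds for isolated compound Du Val singularities with a crepant resolution by Jasso--Muro, which gives the Donovan--Wemyss conjecture (\cite{JM,JKM}).
Triangulated categories of other kinds with several enhancements were found by Schlichting (\cite{Sch}) and, linearly over a field, by Rizzardo--Van den Bergh (\cite{RV1}).

In this paper, we answer the question for surfaces, in the negative.
\begin{thm*}[Theorem \ref{surface}]
The rings
\[
\CC[[x,y,z]]/(x^{13}+y^{13}+z^{13}),\quad
\CC[[x,y,z]]/(x^{13}+y^{13}+z^{13}+x^{11}y^{11}z^{11})
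\]
are not isomorphic, but their singularity categories are equivalent as $\CC$-linear triangulated categories.
For $d\ge17$, the cone over any smooth plane curve of degree $d$ shares its singularity category with uncountably many pairwise non-isomorphic surface singularities, and this category has uncountably many dg enhancements.
\end{thm*}
This is deduced from a finite determinacy theorem.
Put $S=\CC[[x_1,\dots,x_N]]$ with $N\ge3$, and let $\m$ be its maximal ideal.
\begin{thm*}[Theorem \ref{main}]
Let $f$ be a homogeneous polynomial of degree $d\ge3$ with an isolated critical point, and let $W,W'\in f+\m^{d+1}$.
Suppose that
\[
W-W'\in\m^e,\qquad e>\frac{N(d-2)}{2}+\frac{5d}{4}.
\]
Then there is an $S$-linear exact equivalence $\Dsg(S/(W))\simeq\Dsg(S/(W'))$.
\end{thm*}
To explain the bound, give $x_i$ the weight $2/d$ and put $\delta=N(d-2)/d$.
The socle of the Jacobian ring of $f$ has weight $2\delta$, and the hypothesis says that $W-W'$ has weight greater than $\delta+\frac52$.
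Aravena--Liu--Tevelev recently constructed a Gepner type stability condition, in the sense of Toda (\cite{Tod}), on the graded matrix factorizations of $f$ (\cite{ALT}).
Their theorem is the main result that we use without proof.
The global dimension of this stability condition is $\delta$ (\cite{KOT}).

Firstly, we show that every matrix factorization of $W$ is a summand of one having a filtration with semistable associated graded object (Theorem \ref{reduction}).
For these, obstructions of weight greater than $\delta$ vanish.
This gives an additive equivalence as soon as $W-W'$ has weight greater than $\delta+2$.

Secondly, we prove exactness, which is the difficulty specific to surfaces.
The phases of the cone of a morphism between semistable objects of equal phase can differ by $1$.
This leads to the bound $\delta+3$, which is useless for $N=3$, since then $2\delta<\delta+3$.
We therefore apply semistable reduction to a whole triangle at once.
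For a suitable stability condition on triangles, the phases of each vertex of a semistable triangle lie in an interval of length close to $\frac12$ (Proposition \ref{narrow}), and this gives $\delta+\frac52$.

Several of the ideas have precedents.
That a homotopy category does not see higher structure lying far above a homological dimension is the principle of Franke's algebraicity conjecture, proved by Patchkoria--Pstr\k{a}gowski (\cite{PP}).
Hochschild classes of high degree were used to produce exotic triangulated categories in \cite{RV2}.
Our reduction procedure is modelled on Langton's (\cite{Lan}); compare also \cite{ChS}.
Stability conditions on quiver diagrams in a triangulated category are a main tool of \cite{ALT}.
We construct the one that we need directly, by deformation.

The paper is arranged as follows.
Section 2 fixes conventions and states the results that we quote.
Section 3 treats stability conditions on triangles, and Section 4 semistable reduction.
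The equivalence is constructed in Section 5 and applied to surfaces in Section 6.

\section{Preliminaries}
\subsection{Notation}
We fix $S$, $f$, $d$ and $\delta$ as in the introduction.
The letters $W,W'$ denote elements of $f+\m^{d+1}$; these have isolated critical points.
We put $R_W:=S/(W)$, and isomorphisms of such rings are $\CC$-linear.

A matrix factorization $M=(P,D)$ of $W$ is a $\ZZ/2$-graded free $S$-module $P$ of finite rank with an odd endomorphism $D$ such that $D^2=W$.
The $S$-linear maps between two of them form a complex with differential $\partial u=Du-(-1)^{|u|}uD$.
The homotopy category $\HMF(W)$ is equivalent to $\Dsg(R_W)$.
We regard a morphism $M\to\tilde M[1]$ as an odd morphism $M\to\tilde M$.
Up to isomorphism, the exact triangles are those defined by the sequences
\begin{equation}\label{ext}
M_1\longrightarrow M_2=\left(P_1\oplus P_3,\begin{pmatrix}D_1&\alpha\\0&D_3\end{pmatrix}\right)\longrightarrow M_3,
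\end{equation}
where $\alpha:M_3\to M_1$ is odd and closed.
The third morphism is $\alpha$, up to a sign fixed once and for all.

The category $\HMF(W)$ is idempotent complete because $S$ is complete.
It is split-generated by the residue field (\cite[Proposition A.2]{KMV}), that is, by the Koszul factorization
\begin{equation}\label{koszul}
\Bigl(S\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_N),\ \sum_i\bigl(x_i\frac{\partial}{\partial\theta_i}+W_i\theta_i\bigr)\Bigr),
\qquad W=\sum_i x_iW_i,\quad W_i\in\m^{d-1}.
\end{equation}

\subsection{Stability conditions}
A stability condition $(Z,\P)$ on a triangulated category $\T$ consists of a homomorphism $Z:K(\T)\to\CC$ and a compatible slicing, as in \cite[Definition 5.1]{Bri}.
The {\it mass} of an object $E$ with Harder--Narasimhan (HN) factors $A_j$ is $m(E):=\sum_j|Z(A_j)|$.
\begin{defn}
A stability condition has {\it discrete mass} if every bounded interval contains only finitely many masses of semistable objects.
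\end{defn}
In this case the same holds for the masses of all objects.
Moreover, the masses of nonzero objects have a positive lower bound, so $\P(I)$ has finite length for every interval $I$ of length less than $1$.

The distance ${\rm dist}(\P,\Q)$ of two slicings is the least $\rho$ such that $\Q(\phi)\subset\P([\phi-\rho,\phi+\rho])$ for all $\phi$.
It is symmetric and satisfies the triangle inequality (\cite[Section 6]{Bri}).
\begin{thm}[{\cite[Lemma 6.4 and Theorem 7.1]{Bri}}]\label{deform}
The following hold.
\begin{enumerate}
\item
Two stability conditions with the same central charge, whose slicings have distance less than $1$, are equal.
\item
There is a universal constant $\eta_0>0$ with the following property.
Let $(Z,\P)$ have discrete mass, let $0<\eta<\eta_0$, and let $Z':K(\T)\to\CC$ satisfy $|Z'(E)-Z(E)|<\sin(\pi\eta)|Z(E)|$ for all semistable $E\ne0$.
Then there is a stability condition $(Z',\P')$ with ${\rm dist}(\P,\P')<\eta$.
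\end{enumerate}
\end{thm}
In \cite{Bri}, the constant $\eta_0$ depends on $(Z,\P)$ only through the requirement that $\P(I)$ have finite length for intervals of length $8\eta_0$.
This is why it is universal here.

\subsection{Graded matrix factorizations}
In this subsection, we introduce gradings by real numbers.
An index $n\in\{1,2\}$ lets us treat objects ($n=1$) and triangles ($n=2$) together.
\begin{defn}
A {\it weighted module with $n$ levels} is a free $S$-module of finite rank with a basis, each element of which has a parity, a weight in $\RR$, and a level in $\{1,\dots,n\}$.
A {\it map} of weighted modules is an $S$-linear map sending the span of the basis vectors of level one into the span of the basis vectors of level one.
\end{defn}
We give each $x_i$ the weight $2/d$.
Every map $P\to Q$ is a convergent sum of homogeneous ones, and the weights which can occur lie in finitely many sets of the form $\lambda_0+\frac2d\ZZ_{\ge0}$.
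Let $F^\lambda$ denote the space of maps all of whose components have weight $\ge\lambda$.
Then $F^\lambda F^\mu\subset F^{\lambda+\mu}$, and $1+a$ is invertible if $a\in F^\lambda$ with $\lambda>0$.
We write $P\sh{s}$ for $P$ with all weights lowered by $s$, and $\Pi P$ for $P$ with parities reversed.

A {\it homogeneous factorization} is a weighted module with an odd map $D$, homogeneous of weight $1$, such that $D^2=f$.
These form a triangulated category $\cH_n$, whose morphisms are the closed even maps of weight $0$ modulo homotopy.
We have $E[1]\cong\Pi E\sh1$.

Let $\Gamma\subset\RR\times\ZZ/2$ be generated by $(2/d,0)$ and $(1,1)$.
Let $\C_n\subset\cH_n$ consist of the objects for which the pair (weight, parity) of every basis vector lies in $\Gamma$.
Sorting basis vectors by cosets shows that $\cH_n$ is the orthogonal direct sum of translates $\Pi^i\C_n\sh{s}$, one for each coset of $\Gamma$.
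The category $\C_1$ is the usual category of graded matrix factorizations of $f$, with grading shift $\tau=\sh{2/d}$.
By Auslander--Reiten duality its Serre functor is $\tau^{-N}[N]$ (see \cite{KST}).
\begin{defn}[\cite{Tod}]
A stability condition $(Z,\P)$ on $\C_n$ is {\it of Gepner type} if $Z\circ\tau=e^{2\pi i/d}Z$ and $\tau\P(\phi)=\P(\phi+2/d)$ for all $\phi$.
\end{defn}
\begin{thm}[\cite{ALT}]\label{gepner}
The category $\C_1$ has a numerical stability condition $(Z,\P)$ of Gepner type with the support property on its numerical Grothendieck group, which is a lattice of finite rank.
That is, $\|[E]\|\le C_0|Z(E)|$ for some norm, some constant $C_0$, and all semistable $E$.
\end{thm}
This is \cite[Theorem 1.1]{ALT} together with its extension to $N<d$, proved in the same paper.
We fix such a $(Z,\P)$.
Objects of bounded mass have only finitely many numerical classes, so it has discrete mass.

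Any Gepner type stability condition on $\C_n$ extends to $\cH_n$: let $\Pi$ preserve phases and central charges, and let $\sh{s}$ add $s$ to phases and multiply central charges by $e^{i\pi s}$.
The Gepner condition says exactly that this is consistent on $\Gamma$.
The extension has discrete mass if the original one does.
We use the same symbols for it.
\begin{lem}\label{range}
Let $E\in\P([-c_1,c_1])$ and $\tilde E\in\P([-c_2,c_2])$ be objects of $\cH_1$, and put $\kappa=c_1+c_2$.
Then the cohomology of the complex of maps $E\to\tilde E$ is concentrated in weights $[-\kappa,\delta+\kappa]$.
\end{lem}
\begin{pf}
The Serre functor adds $N-2N/d=\delta$ to phases.
By Serre duality, a nonzero morphism from $\P(\phi_1)$ to $\P(\phi_2)$ forces $0\le\phi_2-\phi_1\le\delta$.
This is the bound on the global dimension in \cite[Corollary 4.4]{KOT}.
The cohomology in weight $\lambda$ is $\Hom(E,\tilde E\sh\lambda)\oplus\Hom(E,\Pi\tilde E\sh\lambda)$, so the claim follows by taking HN factors.
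\qed
\end{pf}

\section{Stability conditions on triangles}
An object $E\in\C_2$ has the form (\ref{ext}).
It gives an exact triangle $E_1\to E_2\to E_3\to E_1[1]$ in $\C_1$, where $E_1$ is the part of level one, $E_2$ is the whole factorization and $E_3$ is the quotient.
The functors $E\mapsto E_j$ are exact, and every morphism of $\C_1$ is isomorphic to some $E_1\to E_2$.

The complex of maps $G\to E$ is the kernel of the natural surjection from pairs of maps $(G_1\to E_1,\ G_2\to E_2)$ to maps $G_1\to E_2$.
Hence there is an exact sequence
\begin{equation}\label{les}
\Hom(G_1,E_2[-1])\to\Hom(G,E)\to\bigoplus_{j=1,2}\Hom(G_j,E_j)\to\Hom(G_1,E_2).
\end{equation}
In particular, every commutative square in $\C_1$ lifts to a morphism in $\C_2$, and $E=0$ if $E_1=E_2=0$.
For $t\in\RR$, put
\[
Z_t(E):=e^{i\pi t}Z(E_1)+e^{-i\pi t}Z(E_2),\qquad
\Q_0(\phi):=\{E\in\C_2\mid E_1,E_2\in\P(\phi)\}.
\]
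\begin{lem}
The pair $(Z_0,\Q_0)$ is a stability condition of Gepner type on $\C_2$, with mass $m_0(E)=m(E_1)+m(E_2)$.
\end{lem}
\begin{pf}
By (\ref{les}) there are no morphisms from larger to smaller phases.
Given $E\neq0$, let $\phi$ be the largest phase occurring in $E_1\oplus E_2$, and let $A_j\to E_j$ be the parts of phase $\phi$.
The composite $A_1\to E_2$ factors through $A_2$.
Lift the resulting square to a morphism $A\to E$ with $A\in\Q_0(\phi)$.
The components of its cone are the cones of $A_j\to E_j$.
Induction on the number of phases gives an HN filtration, which induces those of $E_1$ and $E_2$.
The other assertions follow.
\qed
\end{pf}
\begin{prop}\label{arrow}
Let $0<\epsilon<\frac14$.
There is a stability condition $(Z_\epsilon,\Q_\epsilon)$ of Gepner type on $\C_2$, with discrete mass, such that ${\rm dist}(\Q_0,\Q_\epsilon)\le\epsilon$.
\end{prop}
\begin{pf}
Let $t\in[0,\epsilon]$.
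For $0\ne A\in\Q_0(\phi)$, the definition of $Z_t$ gives
\begin{equation}\label{angle}
Z_t(A)=re^{i\pi\psi},\qquad|\psi-\phi|\le\epsilon,\qquad r\ge\cos(\pi\epsilon)\,m_0(A).
\end{equation}
Suppose that $(Z_t,\Q)$ is a stability condition with $\rho:={\rm dist}(\Q_0,\Q)<\frac14$.
We first show that $\rho\le\epsilon$.
Take $0\ne E\in\Q(\theta)$, and let $A\to E\to B$ be the triangle in which $A$ is the first HN factor for $\Q_0$, of phase $\phi$.
Both $A$ and $B$ lie in $\Q_0([\theta-\rho,\theta+\rho])$, hence in the heart $\Q((\theta-\frac12,\theta+\frac12])$.
Thus $A$ is a subobject of the semistable object $E$, so $\psi\le\theta$ in (\ref{angle}), and $\phi\le\theta+\epsilon$.
The last HN factor is treated dually.
This proves $\rho\le\epsilon$.

It follows that the values of $Z_t$ on the $\Q_0$-factors of $E$ have phases within $2\epsilon$ of $\theta$.
Therefore
\begin{equation}\label{uniform}
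m(E_1)+m(E_2)\le C|Z_t(E)|,\qquad C:=\bigl(\cos(\pi\epsilon)\cos(2\pi\epsilon)\bigr)^{-1}.
\end{equation}
A bound on $|Z_t(E)|$ thus leaves finitely many numerical classes for $E_1$ and $E_2$, so $(Z_t,\Q)$ has discrete mass.
We also get $|Z_{t'}(E)-Z_t(E)|\le\pi C|t'-t||Z_t(E)|$.

Fix $0<\eta<\min\{\eta_0,\frac14-\epsilon\}$.
If $t'\in[0,\epsilon]$ and $\pi C|t'-t|<\sin(\pi\eta)$, Theorem \ref{deform}(2) gives a stability condition $(Z_{t'},\Q')$ with ${\rm dist}(\Q_0,\Q')<\epsilon+\eta<\frac14$.
The permitted step does not depend on $t$.
Starting from $t=0$, we reach $t=\epsilon$ in finitely many steps.

Finally, $\phi\mapsto\tau\Q_\epsilon(\phi-2/d)$ is another slicing compatible with $Z_\epsilon$ and within distance $\epsilon$ of $\Q_0$.
It equals $\Q_\epsilon$ by Theorem \ref{deform}(1).
\qed
\end{pf}
The purpose of the deformation is the following estimate for the third vertex.
\begin{prop}\label{narrow}
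Let $E\in\cH_2$ belong to $\Q_\epsilon(0)$.
Then
\[
E_1,E_2\in\P([-\epsilon,\epsilon]),\qquad E_3\in\P([\epsilon,1-\epsilon]).
\]
\end{prop}
\begin{pf}
The sequence (\ref{les}) and the bound ${\rm dist}(\Q_0,\Q_\epsilon)\le\epsilon$ hold in $\cH_2$ as well.
The latter gives the first assertion.
It also shows that $\Q_0([-\epsilon,\epsilon])$ is contained in the heart $\Q_\epsilon((-\frac12,\frac12])$.

Let $K$, $I$, $Q$ be the kernel, image and cokernel of $E_1\to E_2$ in the heart $\P((-\frac12,\frac12])$.
Then $E_3$ is an extension of $Q$ by $K[1]$.
It suffices to show that the phases of $K$ are $\le-\epsilon$ and those of $Q$ are $\ge\epsilon$.
Note that $I\in\P([-\epsilon,\epsilon])$.

Suppose that the first HN factor $A$ of $K$ has phase $\phi>-\epsilon$.
Since $A\subset E_1$, we have $\phi\le\epsilon$.
The object $E_1/A$ has phases $\ge-\epsilon$ as a quotient of $E_1$, and phases $\le\epsilon$ as an extension of $I$ by $K/A$.
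By (\ref{les}) there is a morphism $(A\to0)\to E$ whose cone has components $E_1/A$ and $E_2$.
Its source and its cone lie in $\Q_0([-\epsilon,\epsilon])$.
So $(A\to0)$ is a subobject of $E$ in $\Q_\epsilon((-\frac12,\frac12])$.
Its central charge has phase $\phi+\epsilon>0$, which contradicts the semistability of $E$.

Suppose that the last HN factor $B$ of $Q$ has phase $\phi<\epsilon$.
Then $\phi\ge-\epsilon$.
The kernel of $E_2\to B$ is a subobject of $E_2$ and an extension of $\ker(Q\to B)$ by $I$, so it lies in $\P([-\epsilon,\epsilon])$.
As before, $(0\to B)$ is a quotient of $E$.
Its central charge has phase $\phi-\epsilon<0$, again a contradiction.
\qed
\end{pf}

\section{Semistable reduction}
\subsection{A strict inequality for masses}
We need the case of equality in an instance of Ikeda's triangle inequality for masses (\cite{Ike}).
In this subsection, $(Z,\P)$ is any stability condition.
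\begin{lem}\label{strict}
Let $B\to C\to A\xrightarrow{\gamma}B[1]$ be an exact triangle with $A\in\P(\phi)$ and $B\in\P((-\infty,\phi])$.
Let $B_\phi\to B$ be the part of phase $\phi$, which may be zero.
If $m(C)\ge m(A)+m(B)$, then $\gamma$ factors through $B_\phi[1]$.
In this case the HN factors of $C$ are an extension of $A$ by $B_\phi$, and the remaining HN factors of $B$.
\end{lem}
\begin{pf}
The last assertion follows from the octahedral axiom.
Replacing $B$ and $C$ by the cones of $B_\phi\to B$ and $B_\phi\to C$ lowers both masses by $m(B_\phi)$.
So we may assume $B_\phi=0$, and we must prove $\gamma=0$.
After a rotation we have $\phi=1$.
Put $\A=\P((0,1])$; its subcategory $\P(1)$ is closed under subobjects and quotients.

For $X\in\A$ with HN factors of masses $m_j$ and phases $\phi_j$, and for $0<\psi<1$, put
\[
h_X(\psi):=\max_{X'\subset X}{\rm Im}\bigl(e^{-i\pi\psi}Z(X')\bigr)=\sum_{\phi_j>\psi}m_j\sin\pi(\phi_j-\psi).
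\]
The maximum is attained at the part of $X$ with phases $>\psi$.
By the first expression, $h$ is subadditive on short exact sequences.
By the second, it is continuous in $\psi$ and
\[
\pi\int_0^1h_X(\psi)\,d\psi=m(X)-{\rm Re}\,Z(X).
\]
Hence mass is subadditive on a short exact sequence in $\A$, and it is additive only if $h(\psi)$ is additive for all $\psi$.

The cohomology objects of $B$ and $C$ with respect to $\A$ agree outside degrees $0$ and $1$, and there is an exact sequence
\[
0\to H^0B\to H^0C\to A\to H^1B\to H^1C\to0.
\]
The kernel $K$ and the image $I$ of $A\to H^1B$ lie in $\P(1)$.
Thus $m(K)=m(A)-m(I)$ and $m(H^1C)=m(H^1B)-m(I)$.
Together with $m(H^0C)\le m(H^0B)+m(K)$, this gives $m(C)\le m(A)+m(B)-2m(I)$.
The hypothesis now forces $I=0$ and $h_{H^0C}=h_{H^0B}+h_A$.

Taking $\psi$ close to $1$, we see that the part $T\subset H^0C$ of phase $1$ has mass $m(A)$.
Since $H^0B$ has no nonzero subobject in $\P(1)$, the map $T\to A$ is injective, hence an isomorphism.
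Then $T\to H^0C=\tau_{\le0}C\to C$ splits $C\to A$, and $\gamma=0$.
\qed
\end{pf}

\subsection{Filtered factorizations}
\begin{defn}
A {\it filtered factorization} of $W$ with $n$ levels is a weighted module $P$ with $n$ levels, together with an odd map $D\in F^1$ such that $D^2=W$.
For $M=(P,D)$ we put $\gr M:=(P,\bar D)\in\cH_n$, where $\bar D$ is the component of $D$ of weight $1$.
Two filtered factorizations are {\it equivalent} if they are homotopy equivalent by means of maps and homotopies of arbitrary weights.
\end{defn}
For $n=1$, equivalence means isomorphism in $\HMF(W)$.
For $n=2$, equivalent objects define isomorphic exact triangles in $\HMF(W)$.
\begin{lem}\label{replace}
If $\gr M\cong E$ in $\cH_n$, then $M$ is equivalent to a filtered factorization $\tilde M$ with $\gr\tilde M=E$.
\end{lem}
\begin{pf}
Call a homogeneous factorization {\it trivial} if it has a basis $v,v'$, both of the same level, with $v\mapsto v'\mapsto fv$.
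A map $\partial h:P\to Q$ factors through a sum of trivial objects, namely through $Q\oplus\Pi Q\sh{-1}$ via $p\mapsto(hDp,hp)$ and $(q,q')\mapsto q+Dq'$.
Homogeneous factorizations with closed even maps of weight $0$ form a Krull--Schmidt category, since its morphism spaces are finite dimensional and idempotents split.
Hence $\gr M$ and $E$ become isomorphic in that category after adding trivial summands.

We can transport $D$ along an isomorphism of weight $0$.
We can add a trivial summand to $\gr M$ by adding $v\mapsto v'\mapsto Wv$ to $M$.
It remains to remove a trivial summand of $\gr M$, with basis $v,v'$.
The automorphism of $P$ which sends $v'$ to $Dv$ and fixes the other basis vectors is the identity plus terms of positive weight.
Conjugating by it, we arrange $Dv=v'$ without changing $\gr M$.
Then $Sv\oplus Sv'$ is a contractible subfactorization, and we pass to the quotient.
\qed
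\end{pf}
The following is the main result of this section.
We use $(Z,\P)$ on $\cH_1$ and $(Z_\epsilon,\Q_\epsilon)$ on $\cH_2$, and we count the zero object as semistable.
\begin{thm}\label{reduction}
Every filtered factorization with $n$ levels is equivalent to one whose associated graded object is semistable of phase $0$.
\end{thm}
\begin{pf}
By discreteness of mass, we can choose $M=(P,D)$ in the given equivalence class with $m(\gr M)$ minimal.
Among these, we take one for which the number $p$ of HN factors of $\gr M$ is minimal.
If $p\le1$, a shift of all weights finishes the proof.
Assume $p\ge2$.
Let $\phi_1>\phi_2$ be the two largest phases and put $s_0=\phi_1-\phi_2$.
Let $A\to\gr M\to B$ be the triangle in which $A$ is the first HN factor.
By Lemma \ref{replace} we may assume that
\[
P=P_A\oplus P_B,\qquad D=\begin{pmatrix}D_A&\alpha\\ \beta&D_B\end{pmatrix},
\]
where $A=(P_A,\bar D_A)$, $B=(P_B,\bar D_B)$, and all components of $\beta$ have weight $>1$.

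Let $s\in(0,s_0]$ be maximal with $\beta\in F^{1+s}$.
Replace $P_A$ by $P_A\sh{-s}$.
This raises the weights in $\alpha$ by $s$ and lowers those in $\beta$ by $s$, so it gives a filtered factorization $M_s$ equivalent to $M$.
There is an exact triangle
\[
B\to\gr M_s\to A\sh{-s}\to B[1],
\]
whose last morphism is given by the component $\beta_{1+s}$ of $\beta$.
The phase of $A\sh{-s}$ is $\phi_1-s\ge\phi_2$, and $m(\gr M_s)\ge m(A)+m(B)$ by minimality.
So Lemma \ref{strict} applies.

If $s=s_0$, then $\gr M_s$ has the same mass as $\gr M$ and only $p-1$ HN factors, which is impossible.
Hence $s<s_0$.
Then $B$ has no part of phase $\phi_1-s$, so $\beta_{1+s}=\bar D_Bk-k\bar D_A$ for an even map $k:P_A\to P_B$, of weight $s$ for the original weights.
Replace $D$ by $(1+k)D(1-k)$.
This does not change $\gr M$, and it replaces $\beta$ by
\[
\beta+kD_A-D_Bk-k\alpha k,
\]
all of whose components have weight $>1+s$.
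We can repeat this indefinitely, with $s<s_0$ strictly increasing.
But maps $P_A\to P_B$ have only finitely many possible weights below $1+s_0$, a contradiction.
\qed
\end{pf}
Let $\T_W\subset\HMF(W)$ be the full subcategory of objects isomorphic to a filtered factorization with one level.
\begin{lem}\label{dense}
The subcategory $\T_W$ is triangulated, and its idempotent completion is $\HMF(W)$.
Every exact triangle in $\T_W$ is isomorphic to the triangle of a filtered factorization with two levels.
\end{lem}
\begin{pf}
Clearly $\T_W$ is closed under shifts.
Suppose that $M_1$ and $M_3$ in (\ref{ext}) are filtered.
After lowering all weights of $M_3$ sufficiently, we have $\alpha\in F^1$.
Then $M_2$ is filtered, and we may give $P_1$ level one and $P_3$ level two.
Finally, the split-generator (\ref{koszul}) is filtered when each $\theta_i$ has weight $2/d-1$.
\qed
\end{pf}

\section{Equivalences of singularity categories}
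In this section, we prove Theorem \ref{main}.
Let $W-W'\in\m^e$, and assume that $w:=2e/d>\delta+\frac52$.
Choose $c\in(\frac14,\frac12)$ such that
\begin{equation}\label{nu}
\nu:=w-2-2c>\delta,
\end{equation}
and put $\epsilon:=\frac12-c$.
Then $0<\epsilon<\frac14$ and $\nu>0$.
Filtered factorizations have one level unless we say otherwise.
We say that $M$ has {\it radius $r$} if $\gr M\in\P([-r,r])$.

\subsection{Companions}
\begin{lem}\label{solve}
Let $M,\tilde M$ be filtered factorizations of the same potential, of radii $r_1,r_2$, and put $\kappa=r_1+r_2$.
The following hold for maps $M\to\tilde M$.
\begin{enumerate}
\item
If $\lambda>\delta+\kappa$, every closed element of $F^\lambda$ lies in $\partial F^{\lambda-1}$.
\item
If $\lambda\le-\kappa$ and $\partial h\in F^{\lambda+1}$, then $h\in F^\lambda+{\rm im}\,\partial$.
In particular, every cohomology class has a representative in $F^{-\kappa}$.
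\end{enumerate}
\end{lem}
\begin{pf}
Let $\bar\partial$ be the differential for $\gr M$ and $\gr\tilde M$.
In (1), the lowest component of a closed element is $\bar\partial$-closed, so it equals $\bar\partial k$ by Lemma \ref{range}.
Subtract $\partial k$ and repeat.
The weights tend to infinity, so the sum of the maps $k$ converges.
In (2), a lowest component of $h$ of weight $<\lambda$ is $\bar\partial$-closed, and it is removed in the same way.
Finitely many steps suffice.
\qed
\end{pf}
\begin{defn}
A {\it companion} of a filtered factorization $M=(P,D)$ of $W$ is a filtered factorization $M'=(P,D')$ of $W'$, on the same weighted module, with $D'-D\in F^{w-1}$.
\end{defn}
Since $w>2$, we have $\gr M'=\gr M$.
We write $\partial'$ for the differential on maps between companions.
It satisfies
\begin{equation}\label{diff}
(\partial'-\partial)F^\lambda\subset F^{\lambda+w-1}.
\end{equation}
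Everything in this section is symmetric in $W$ and $W'$.
\begin{lem}\label{companion}
The following hold.
\begin{enumerate}
\item
Every filtered factorization of radius $c$ has a companion.
\item
Let $M,\tilde M,\kappa$ be as in Lemma \ref{solve}, with companions $M',\tilde M'$.
Let $u\in F^\lambda$ be $\partial$-closed, where $\lambda\ge\kappa-2c$.
Then there is a $\partial'$-closed map $u'$ of the same parity with $u'-u\in F^{\lambda+w-2}$.
\end{enumerate}
\end{lem}
\begin{pf}
We prove (1).
Suppose that $\tilde D\in D+F^{w-1}$ is odd and that $o:=\tilde D^2-W'$ has lowest weight $\lambda\ge w$.
If $W\ne W'$, this holds for $\tilde D=D$.
Since $o$ commutes with $\tilde D$, its lowest component commutes with $\bar D$.
As $\lambda>\delta+2c$, Lemma \ref{range} shows that this component is $\bar Dk+k\bar D$ with $k$ odd of weight $\lambda-1$.
The weight of $k^2$ is $2\lambda-2>\lambda$.
So all components of $(\tilde D-k)^2-W'$ have weight $>\lambda$.
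Iterating, we obtain $D'$ as a limit.

For (2), the element $\partial'u=(\partial'-\partial)u$ is $\partial'$-closed and lies in $F^{\lambda+w-1}$, and $\lambda+w-1>\delta+\kappa$.
By Lemma \ref{solve}(1) it equals $\partial'a$ with $a\in F^{\lambda+w-2}$.
Put $u'=u-a$.
\qed
\end{pf}
For each filtered factorization $L$ of $W$ of radius $0$, choose a companion $L'$.
We say that closed maps $z:L\to\tilde L$ and $z':L'\to\tilde L'$ of the same parity {\it match} if
\[
z,z'\in F^{-2c},\qquad z-z'\in F^\nu.
\]
\begin{prop}\label{functor}
There is an $S$-linear equivalence $\Phi:\T_W\to\T_{W'}$, commuting with the shift, such that $\Phi(L)=L'$, and $\Phi[z]=[z']$ whenever $z$ and $z'$ match.
\end{prop}
\begin{pf}
By Theorem \ref{reduction}, it suffices to work with objects of radius $0$.
Every class of maps $L\to\tilde L$ has a representative $z\in F^0$ by Lemma \ref{solve}(2).
This has a match $z'\in F^0$ by Lemma \ref{companion}(2).

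Suppose that $z$ and $z'$ match and that $z=\partial h$.
By Lemma \ref{solve}(2) we may take $h\in F^{-2c-1}$.
Then (\ref{diff}) gives
\[
z'-\partial'h=(z'-z)+(\partial-\partial')h\in F^\nu.
\]
This element is $\partial'$-closed, hence exact by (\ref{nu}) and Lemma \ref{solve}(1).
So $z'$ is exact.
Matching pairs form an $S$-module, and the situation is symmetric.
Therefore $[z]\mapsto[z']$ is a well-defined $S$-linear bijection in each parity.

Identities match, and composites of matching maps in $F^0$ match.
So $\Phi$ is a fully faithful functor on even and odd morphisms.
It commutes with the shift, because $L[1]$ is characterized by an odd isomorphism with $L$.

Let $L''$ be a filtered factorization of $W'$ of radius $0$.
By symmetry it is a companion of some $L$.
The identity of the underlying module, as a map $L'\to L''$, has differential in $F^{w-1}$.
By Lemma \ref{solve}(1), there is $a\in F^{w-2}$ such that $1-a$ is closed.
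This is an isomorphism $L'\cong L''$, so $\Phi$ is essentially surjective.
\qed
\end{pf}

\subsection{Exactness}
The next lemma allows us to compute $\Phi$ with factorizations of radius $c$.
\begin{lem}\label{compare}
Let $M$ have radius $c$, let $M'$ be a companion, and let $L\cong M$ have radius $0$.
There are closed even maps in $F^{-c}$
\[
a:L\to M,\quad b:M\to L,\quad a':L'\to M',\quad b':M'\to L',
\]
with $a'-a,\ b'-b\in F^{w-2-c}$, such that $a,b$ are mutually inverse in $\HMF(W)$ and $a',b'$ are mutually inverse in $\HMF(W')$.
\end{lem}
\begin{pf}
Lemma \ref{solve}(2) gives $a$ and $b$.
Lemma \ref{companion}(2), with $\kappa=c$ and $\lambda=-c$, gives $a'$ and $b'$.
The maps $ba$ and $b'a'$ match, so $[b'a']=\Phi(1)=1$.
Write $ab=1+\partial h$.
By Lemma \ref{solve}(2), with $\kappa=2c$, we may take $h\in F^{-2c-1}$.
Then
\[
a'b'-\partial'h=1+(a'b'-ab)+(\partial-\partial')h\in1+F^\nu.
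\]
This closed map is invertible, so $[a'b']$ is an isomorphism.
Hence $[a']$ and $[b']$ are mutually inverse.
\qed
\end{pf}
\begin{prop}\label{exact}
The functor $\Phi$ is exact.
\end{prop}
\begin{pf}
Consider an exact triangle in $\T_W$.
By Lemma \ref{dense} and Theorem \ref{reduction} for $n=2$, we may assume that it is given by a filtered factorization (\ref{ext}) whose associated graded object lies in $\Q_\epsilon(0)$.
By Proposition \ref{narrow}, the three factorizations
\[
N_1:=M_1,\qquad N_2:=M_2,\qquad N_3:=M_3\sh{-\tfrac12}
\]
have radius $c$.
Let $y_j:N_j\to N_{j+1}$, for $j\in\ZZ/3$, be the inclusion, the projection and the odd map $\alpha$.
Then $y_1\in F^0$ and $y_2,y_3\in F^{1/2}$.

Choose companions $N_1'$ and $N_3'$, with differentials $D_1'$ and $D_3'$.
By Lemma \ref{companion}(2), there is a closed odd map $\alpha':N_3'\to N_1'$ with $\alpha'-\alpha\in F^{w-3/2}$.
For the weights of $M_3$, this means $\alpha'-\alpha\in F^{w-1}$.
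Hence
\[
N_2':=\left(P_1\oplus P_3,\begin{pmatrix}D_1'&\alpha'\\0&D_3'\end{pmatrix}\right)
\]
is a companion of $N_2$.
The maps $y_1':=y_1$, $y_2':=y_2$ and $y_3':=\alpha'$ define an exact triangle in $\HMF(W')$.
For each $j$ we have $y_j,y_j'\in F^0$ and $y_j'-y_j\in F^{w-2}$.

By Theorem \ref{reduction} for $n=1$, there are $L_j\cong N_j$ of radius $0$.
Let $a_j,b_j,a_j',b_j'$ be given by Lemma \ref{compare}, and put
\[
z_j:=b_{j+1}y_ja_j,\qquad z_j':=b_{j+1}'y_j'a_j'.
\]
These maps lie in $F^{-2c}$, and $z_j'-z_j\in F^{w-2-2c}=F^\nu$.
So they match, and $\Phi[z_j]=[z_j']$.
The triangle $(z_j)$ is isomorphic to the given triangle $(y_j)$.
Its image $(z_j')$ is isomorphic to the exact triangle $(y_j')$.
\qed
\end{pf}
\begin{thm}\label{main}
Let $W,W'\in f+\m^{d+1}$ satisfy $W-W'\in\m^e$, where $4e>2N(d-2)+5d$.
Then there is an $S$-linear exact equivalence $\Dsg(R_W)\simeq\Dsg(R_{W'})$.
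\end{thm}
\begin{pf}
The hypothesis is the inequality $w>\delta+\frac52$.
Propositions \ref{functor} and \ref{exact} give an $S$-linear exact equivalence $\T_W\simeq\T_{W'}$.
By \cite[Theorem 1.5]{BS} it extends to an exact equivalence of idempotent completions.
These are $\HMF(W)$ and $\HMF(W')$ by Lemma \ref{dense}.
\qed
\end{pf}

\section{Surface singularities}
It remains to distinguish the rings.
Let $J$ be the ideal generated by the partial derivatives of $f$.
They form a regular sequence, so $\Jac(f):=S/J$ is a graded Gorenstein ring with socle in degree $N(d-2)$.
Since $d\ge3$, they have no linear syzygies.
Hence the algebraic group $G_f\subset{\rm GL}_N(\CC)$ of linear substitutions fixing $f$ has zero Lie algebra, and is finite.
The following lemma is standard.
\begin{lem}\label{moduli}
Let $g,g'$ be homogeneous of degree $e>d$.
If $R_{f+g}\cong R_{f+g'}$, then $g'\equiv\mu A(g)$ modulo $J$ for some $\mu\in\CC^*$ and $A\in G_f$.
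\end{lem}
\begin{pf}
There are an automorphism $\varphi$ of $S$ and a unit $v$ with $\varphi(f+g)=v\cdot(f+g')$.
Define an automorphism $\psi$ by $\psi(x_i)=v^{-1/d}\varphi(x_i)$, and let $A$ be its linear part.
Then $\psi(f)+v^{-1}\varphi(g)=f+g'$.
It follows that $A\in G_f$ and
\[
\psi(f)-f\equiv g'-\mu A(g)\pmod{\m^{e+1}}
\]
for some $\mu\in\CC^*$.
Write $\psi=\exp(\xi)\circ A$, where $\xi$ is a derivation with $\xi(\m)\subset\m^2$.
Then $\psi(f)-f=\xi f+\frac12\xi^2f+\cdots$ has the same initial form as $\xi f\in J$.
Since $J$ is homogeneous, we get $g'-\mu A(g)\in J$.
\qed
\end{pf}
For the assertion on enhancements, we use the following.
\begin{thm}[{\cite[Theorem 5.9]{HK}}]\label{huakeller}
If the $\ZZ$-graded dg singularity categories of $R_W$ and $R_{W'}$ are quasi-equivalent over $\CC$, then $R_W\cong R_{W'}$.
\end{thm}
\begin{thm}\label{surface}
Let $f\in\CC[x,y,z]$ define a smooth plane curve of degree $d$.
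Let $j\ge0$ be an integer with $d>4j+12$, and put $e=3d-6-j$.
Let $V$ be a complement of $J$ in the space of forms of degree $e$.
The following hold.
\begin{enumerate}
\item
For every $g\in V$, there is a $\CC$-linear exact equivalence $\Dsg(R_{f+g})\simeq\Dsg(R_f)$.
\item
We have $\dim V=\binom{j+2}{2}$, and $R_{f+g}\not\cong R_f$ for $0\ne g\in V$.
The elements of $V$ giving any one isomorphism class of rings lie on finitely many lines through the origin.
\item
The category $\Dsg(R_f)$ has at least two dg enhancements up to quasi-equivalence if $d\ge13$, and uncountably many if $d\ge17$.
\end{enumerate}
\end{thm}
\begin{pf}
For $N=3$ the hypothesis of Theorem \ref{main} reads $4e>11d-12$, which is $d>4j+12$.
This proves (1).
By Gorenstein duality, $\dim V$ is the dimension of $\Jac(f)$ in degree $j$.
This is $\binom{j+2}{2}$, because $j<d-1$.
The rest of (2) is Lemma \ref{moduli}.
By (1), the dg singularity category of each $R_{f+g}$ is an enhancement of $\Dsg(R_f)$.
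So (3) follows from (2) and Theorem \ref{huakeller}, with $j=0$ and $j=1$.
\qed
\end{pf}
\begin{eg}
For $f=x^{13}+y^{13}+z^{13}$ we have $J=(x^{12},y^{12},z^{12})$.
Taking $j=0$ and $g=x^{11}y^{11}z^{11}$, we obtain the pair of rings in the introduction.
\end{eg}
We do not claim that the constant $\frac52$, or the degree $13$, is optimal.
It would be interesting to find the smallest multiplicity of a hypersurface singularity of dimension two which is not determined by its triangulated singularity category.

\end{document}
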